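\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[mathscr]{euscript}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sA}{{\mathscr A}}
\newcommand{\sL}{{\mathscr L}}
\newcommand{\sP}{{\mathscr P}}
\newcommand{\sR}{{\mathscr R}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\sd}{{\mathsf d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{{\mathrm{SL}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
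\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Zero-Dimensional Spectrum Without Separation of Variables]{Zero-Dimensional Spectrum for Limit-Periodic Schr\"odinger and Maxwell Operators, Without Separation of Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a generic limit-periodic potential on $\R^d$ that is even in each coordinate gives a Schr\"odinger operator whose spectrum is a Cantor set of Hausdorff dimension zero. For $d\ge2$, the earlier examples were sums of functions of one variable. We prove the same result for the Maxwell operator of an isotropic nonmagnetic dielectric in $\R^3$. One step uses a variant of the commutator criterion of Bucaj et al.\ for the growth of transfer matrices.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Spectral gaps are plentiful in one dimension and scarce in all the others.

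For periodic Schr\"odinger operators this is a theorem: when $d\ge2$, a smooth periodic potential produces only finitely many gaps \cite{Parnovski}. Beyond the periodic case the picture is less clear. Does a typical uniform limit of periodic potentials keep any bands? Can a given crystal be made to forbid almost every energy by an arbitrarily small change? Can a dielectric forbid almost every frequency of light?

The main results on the first question are due to Moser \cite{Moser} and Avron--Simon \cite{AS} (generic Cantor spectrum on the line), Avila \cite{Avila} and Damanik--Fillman--Lukic \cite{DFL} (generic zero-measure spectrum on $\Z$ and on $\R$), Karpeshina--Lee \cite{KL} (a half-line in the spectrum in $\R^2$, when the periodic approximants converge very fast), and Damanik--Fillman--Gorodetski \cite{DFG} (examples in $\R^d$ with zero-dimensional spectrum).

The examples of \cite{DFG} have the form $\sum_i v(x_i)$, so their spectra are sums of one-dimensional spectra. Such potentials are nowhere dense, and the method says nothing near a periodic potential as simple as $\cos(2\pi x_1)\cos(2\pi x_2)$. Nor does it apply to Maxwell's equations in a three-dimensional dielectric, where the polarizations are coupled. There the literature concerns the presence of gaps; see \cite{Filonov} for a rigorous construction, \cite{Itin, Maiwald} for numerical and heuristic work, and \cite{AGQ} for an announcement of periodic media with infinitely many gaps. To our knowledge, it has been open whether such a dielectric can have spectrum of measure zero, or no absolutely continuous spectrum.

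In this paper we show that zero-dimensional spectrum does not depend on separation of variables. It is generic among all limit-periodic potentials, and all limit-periodic permittivities, that are even in each coordinate. In particular, the question for dielectrics has a positive answer.

One of our lemmas is related to an idea of Bucaj, Damanik, Fillman, Gerbuz, VandenBoom, Wang, and Zhang \cite{BDFGVWZ}. They certify the growth of random words in two transfer matrices $A$ and $B$ by means of $\det[A,B]$, an analytic function of the energy with a discrete zero set, and they use inverse spectral theory to pass between potentials and transfer matrices. Eichinger--Fillman--Gwaltney--Luki\'c \cite{EFGL} combined this idea with Avila's method to obtain thin spectra in one dimension. Lemma~\ref{l:growth} is an effective variant of the commutator criterion. In our construction, we first choose transfer matrices that are compatible with every mirror-symmetric background in $\R^d$, and then find smooth coefficients that have these transfer matrices to high order.

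\subsection{Main Result}
Let $\sP$ be the space of continuous functions $f:\R^d\to\R$ that are $p\Z^d$-periodic for some $p\in\N$ and satisfy
\begin{equation}\tag{Even}\label{even}
f(\pm x_1,\dots,\pm x_d)=f(x_1,\dots,x_d)\quad\text{for all choices of signs.}
\end{equation}
Let $\sL$ be the closure of $\sP$ in the uniform norm, and put $\sL_+=\{f\in\sL:\inf f>0\}$. For $V\in\sL$, and for $d=3$ and $\eps\in\sL_+$, we consider
\[
H_V=-\Delta+V,\qquad \cM_\eps=\curl\eps^{-1}\curl .
\]
The first operator acts in $L^2(\R^d)$. The second is defined by its quadratic form on the divergence-free fields in $L^2(\R^3;\C^3)$. By a \emph{Cantor set} we mean a closed, nowhere dense, possibly unbounded subset of $\R$ without isolated points.

Periodic coefficients are dense and give band spectrum, so thin spectrum cannot occur on an open set of coefficients. It does occur on a residual set.

\begin{theorem}\label{t:main}
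\leavevmode
\begin{enumerate}
\item[(a)] Let $d\ge1$. For every $V$ in a dense $G_\delta$ subset of $\sL$, the spectrum of $H_V$ is a Cantor set of Hausdorff dimension zero, and it is purely singular continuous.
\item[(b)] Let $d=3$. The same holds for $\cM_\eps$, for every $\eps$ in a dense $G_\delta$ subset of $\sL_+$.
\end{enumerate}
\end{theorem}

Thus there are isotropic nonmagnetic dielectrics, arbitrarily close to any given one in $\sL_+$, for which almost every frequency lies in a complete gap. Condition \eqref{even} is used in an essential way, in Lemma~\ref{l:fold}. We do not know whether zero-measure spectrum remains generic without it.

\section{Proof of Theorem}

\subsection{An Effective Form of the Commutator Criterion}
We need growth estimates that are polynomial in the size of the perturbation. The following lemma provides them. Its proof is the variance inequality for martingales in nonpositive curvature; compare \cite{Sturm}.

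\begin{lemma}\label{l:growth}
Let $A,B\in\SL(2,\R)$ satisfy $\det(AB-BA)=-4\sinh^2(\ell/2)$ with $\ell>0$. Let $g_1,\dots,g_n$ be independent, each equal to $AB$ or $BA$ with probability $\frac12$. Then
\[
\E\,(\log\|g_1\cdots g_n\|)^2\ge n\ell^2/4 .
\]
\end{lemma}

\begin{proof}
Let $\varrho$ be the hyperbolic distance on the upper half-plane, so that $\varrho(i,gi)=2\log\|g\|$. We have $\tr((AB)^{-1}BA)=2-\det(AB-BA)=2\cosh\ell$. Hence $\varrho(ABz,BAz)\ge2\ell$ for every $z$.

Put $z_n=i$, and let $z_{j-1}$ be the midpoint of $ABz_j$ and $BAz_j$. Set $p_j=g_1\cdots g_jz_j$. Given $g_1,\dots,g_{j-1}$, the two possible values of $p_j$ are at least $2\ell$ apart and have midpoint $p_{j-1}$. If $m$ is the midpoint of $x$ and $y$, nonpositive curvature gives
\[
\tfrac12\varrho(i,x)^2+\tfrac12\varrho(i,y)^2\ge\varrho(i,m)^2+\tfrac14\varrho(x,y)^2 .
\]
So $\E\varrho(i,p_j)^2\ge\E\varrho(i,p_{j-1})^2+\ell^2$, and we sum over $j$.
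\end{proof}

We write
\[
J=\begin{bmatrix}0&1\\-1&0\end{bmatrix},\quad
\sigma_1=\begin{bmatrix}0&1\\1&0\end{bmatrix},\quad
\sigma_3=\begin{bmatrix}1&0\\0&-1\end{bmatrix},\quad R_k=e^{kJ}.
\]
Given $t\in\R$ and a $P$-periodic sequence $\omega:\Z\to\{0,\pm1\}$, let $D_\star$ be the self-adjoint operator $-J\partial_x$ in $L^2(\R;\C^2)$ with the jump conditions
\begin{equation}\label{jump}
Y(n+)=e^{t\omega_n\sigma_3}Y(n-),\qquad n\in\Z .
\end{equation}
The discriminant of the equation $D_\star Y=kY$ is
\[
\Delta(k,t)=\tr\big(R_ke^{t\omega_P\sigma_3}\cdots R_ke^{t\omega_1\sigma_3}\big).
\]

\begin{prop}\label{p:thin}
Let $I\subset(0,\infty)$ be a compact interval. For every small $\eta>0$ there are an odd sequence $\omega$ of period $P\le\eta^{-29}$, and at most $2P$ functions $k_l:\R\to\R$ with Lipschitz constant $1$, such that
\[
t\in\eta I,\quad k\in[0,\pi],\quad|\Delta(k,t)|\le2\quad\Longrightarrow\quad\min_l|k-k_l(t)|\le\pi e^{-1/\eta}.
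\]
\end{prop}

\begin{proof}
Let $A=R_k$ and $B=R_ke^{t\sigma_3}$. Since $AB-BA=-2\sin k\,\sinh t\,R_k\sigma_1$,
\[
\det(AB-BA)=-4\sin^2k\,\sinh^2t .
\]
The exceptional set is therefore $\pi\Z$. Put $n=\lceil\eta^{-7}\rceil$. We first find one word in $A,B$ that, for every $k\in\R$ and $t\in\eta I$, has a subword of norm at least $e^{1/\eta}$.

If $|\sin k|<t/4$, then $|\tr B|=2|\cos k|\cosh t\ge2\cosh(t/2)$. So $\|B^n\|\ge e^{nt/2}\ge e^{1/\eta}$.

If $|\sin k|\ge t/4$, Lemma~\ref{l:growth} applies with $\ell\ge t^2/4$. As $0\le\log\|g_1\cdots g_n\|\le nt$, this logarithm is at least $\sqrt n\,\ell/4\ge2/\eta$ with probability at least $3\ell^2/(16nt^2)\ge n^{-2}$. The set of such $(k,t)\in[0,2\pi]\times\eta I$ has an $e^{-2n}$-net with at most $e^{5n}$ points. Take $6n^3$ independent words $g_1\cdots g_n$. With probability at least $1-e^{5n}e^{-6n}>0$, at each point of the net one of them has norm at least $e^{2/\eta}$. Each word is $e^n$-Lipschitz in $(k,t)$, so the bound $e^{1/\eta}$ holds on the whole set.

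Concatenate these words and $B^n$. The result is encoded by $\omega_1,\dots,\omega_L\in\{0,1\}$ with $L=12n^4+n$. Extend $\omega$ to an odd sequence of period $P=2L+2$.

We now convert growth into short bands, as in \cite{Avila}. Let $\mathcal T_j$ be the cyclic permutation of the product defining $\Delta$ whose rightmost factor is the $j$th. Then
\[
\partial_k\Delta=\sum_{j=1}^P\tr(J\mathcal T_j),\qquad\partial_t\Delta=\sum_{j=1}^P\omega_j\tr(\sigma_3\mathcal T_j).
\]
If $|\Delta|<2$, we can write $\mathcal T_j=Z_jR_\vartheta Z_j^{-1}$ with $\Delta=2\cos\vartheta$ and $Z_{j+1}=R_ke^{t\omega_j\sigma_3}Z_j\in\SL(2,\R)$. Since $Z_jJZ_j^{-1}=Z_jZ_j^TJ$,
\begin{equation}\label{deriv}
|\partial_t\Delta|\le|\sin\vartheta|\sum_j\|Z_j\|_{\mathrm{HS}}^2=|\partial_k\Delta| .
\end{equation}
So the zero set of $\Delta$ in $\R^2$ consists of graphs of $1$-Lipschitz functions $k_l(t)$, one through each zero of $\Delta(k,0)=2\cos Pk$. We keep those with $k_l(0)\in[-1,\pi+1]$.

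Every subword has the form $Z_iZ_j^{-1}$. For $t\in\eta I$, \eqref{deriv} thus gives $|\partial_k\arccos(\Delta/2)|\ge\frac12e^{1/\eta}$ wherever $|\Delta|<2$. Each such $k$ is within $\pi e^{-1/\eta}$ of a zero. Finally, such $k$ are dense in $\{|\Delta|\le2\}$. Indeed, $\Delta(\cdot,t)$ is an open map of $\C$, and by self-adjointness it takes values in $(-2,2)$ only on $\R$.
\end{proof}

\subsection{Jumps Across Mirror Planes}
For a smooth real periodic function $q$, let
\[
D_q=-J\partial_x-q\sigma_1=\begin{bmatrix}0&-\partial_x-q\\ \partial_x-q&0\end{bmatrix}.
\]
Let $D$ be $D_q$ or $D_\star$; both anticommute with $\sigma_3$. We work in $L^2(\R;\C^2)^{\otimes d}$, which is the space of square-integrable differential forms on $\R^d$. Write $D_i$, $J_i$, $\sigma_3^{(i)}$ for operators acting in the $i$th factor, and put
\[
\gamma_i=\prod_{l<i}\sigma_3^{(l)},\qquad\pi_i^\pm=\tfrac12\big(1\pm\sigma_3^{(i)}\big),\qquad
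\sd=\sum_i\gamma_i\pi_i^-D_i,\qquad\sd^*=\sum_i\gamma_i\pi_i^+D_i .
\]
For $D=D_q$, the operator $\sd=\sum_i dx_i\wedge(\partial_i-q(x_i))$ is Witten's deformed exterior derivative \cite{Witten}. In both cases $\sd^2=0$ and the operators $\gamma_iD_i$ anticommute. Hence
\begin{equation}\label{hodge}
\|\sd U\|^2+\|\sd^*U\|^2=\sum_i\|D_iU\|^2 .
\end{equation}

Call $f\in\sP$ \emph{flat} if it is smooth and $\Z^d$-periodic and, for some $\delta_0>0$ and each $i$, we have $\partial_if=0$ on the \emph{$i$th collar} $\{\dist(x_i,\Z)<\delta_0\}$. For flat $V$ and flat $\eps>0$, define
\[
\cH[D]=\sd^*\sd+\sd\,\eps^{-1}\sd^*+V
\]
by the closed form
\begin{equation}\label{form}
\sum_{i,j}\langle g_{ij}D_iU,D_jU\rangle+\langle VU,U\rangle,\qquad
g_{ij}=\gamma_i\gamma_j\big(\pi_i^-\pi_j^-+\eps^{-1}\pi_i^+\pi_j^+\big),
\end{equation}
on $\bigcap_i\operatorname{Dom}D_i$. The matrices $g_{ij}$ are diagonal. The operator preserves the degree of forms, and on functions
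\begin{equation}\label{zeroforms}
\cH[D_q]=-\Delta+V+\sum_i(q'+q^2)(x_i).
\end{equation}
The same definitions make sense on the torus $(\R/L\Z)^d$ whenever $L\in\N$ is a period of $D$.

Let $E_1(\theta)\le E_2(\theta)\le\cdots$, $\theta\in\R^d$, be the Bloch eigenvalues of the $\Z^d$-periodic operator $\cH[-J\partial_x]$. By \eqref{hodge} and the min-max principle, $E_j\to\infty$ uniformly, and each $E_j$ is Lipschitz in $\theta$ and locally Lipschitz in $\eps$ for the uniform norm.

The next lemma says that the jumps do not change the dispersion relation. They only restrict the quasimomentum. A one-dimensional ancestor is the spectral formula for equilateral metric graphs \cite{Below}.

\begin{lemma}\label{l:fold}
Let $L\in P\N$. Every eigenvalue of $\cH[D_\star]$ on $(\R/L\Z)^d$ equals $E_j(\theta)$ for some $j$ and some $\theta\in[0,\pi]^d$ with $|\Delta(\theta_i,t)|\le2$ for all $i$.
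\end{lemma}

\begin{proof}
Record $Y$ through the $2L$ functions $Y(n+x)$ and $\sigma_3Y(n-x)$, where $n\in\Z/L\Z$ and $0<x<\frac12$. This identifies $L^2(\R/L\Z;\C^2)$ with $L^2((0,\frac12);\C^2)\otimes\C^{2L}$. The operator $D_\star$ becomes $-J\partial_x$ with boundary conditions
\[
(\sigma_3\otimes a)Y(0)=Y(0),\qquad(\sigma_3\otimes b)Y(\tfrac12)=Y(\tfrac12).
\]
Here $b$ exchanges the two half-cells meeting at each half-integer. On the two half-cells meeting at $n$, the matrix $a$ is the orthogonal reflection fixing $(e^{t\omega_n},1)$. So $a$ and $b$ are self-adjoint and unitary.

Folding the Bloch condition $Y(x+1)=e^{i\theta}Y(x)$ in the same way gives the pair
\[
\begin{bmatrix}0&1\\1&0\end{bmatrix},\qquad\begin{bmatrix}0&e^{i\theta}\\e^{-i\theta}&0\end{bmatrix}.
\]
By the theory of two projections \cite{Halmos}, $(a,b)$ is an orthogonal sum of blocks. Each block is equivalent to this pair with $0<\theta<\pi$, or to a one-dimensional summand of it with $\theta\in\{0,\pi\}$. On such a block $\theta$ is an eigenvalue of $-J\partial_x$. For $\theta=0$ the eigenfunction is constant, and for $\theta=\pi$ its components are multiples of $\cos\pi x$ and $\sin\pi x$. So $D_\star Y=\theta Y$ has a periodic solution, and $|\Delta(\theta,t)|\le2$.

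Now fold in all $d$ variables. By \eqref{even} and periodicity, $V$ and $g_{ij}$ become functions on $(0,\frac12)^d$ that act trivially on $(\C^{2L})^{\otimes d}$. The form \eqref{form} therefore splits along the tensor products of the blocks. Each piece is a summand of the Bloch problem with quasimomentum $(\theta_1,\dots,\theta_d)$.
\end{proof}

\subsection{An Inverse Problem}
The equation $D_qY=kY$ reads $Y'=(kJ+q\sigma_3)Y$. If $q$ has compact support, then $Y(x)=R_{kx}Y_\pm$ near $\pm\infty$, and we define $\mathcal S(k;q)$ by $Y_+=\mathcal S(k;q)Y_-$. No smooth $q$ reproduces a nontrivial jump for all $k$, because $\mathcal S(k;q)\to1$ as $k\to\infty$. It can do so to any finite order at $k=0$. For approximations of such jumps to lowest order, see \cite{GH}.

\begin{lemma}\label{l:profile}
Let $M\in\N$. There is an odd analytic map $t\mapsto q_t$, from a neighborhood of $0$ into a finite-dimensional space of real even functions in $C_c^\infty(-1,1)$, such that
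\[
\mathcal S(k;q_t)=e^{t\sigma_3}+O(k^{M+1})\qquad(k\to0).
\]
\end{lemma}

\begin{proof}
The function $Z=R_{-kx}Y$ solves $Z'=q\sigma_3R_{2kx}Z$. Take $q=tp$ with $p$ even. The $r$th term of the Dyson series is
\[
t^r\sigma_3^r\int_{x_1<\dots<x_r}p(x_1)\cdots p(x_r)\,R_{2k(x_1-x_2+\dots\pm x_r)}\,dx .
\]
For odd $r$, the substitution $x_j\mapsto-x_{r+1-j}$ shows that the sine part vanishes. Thus
\[
\mathcal S=f_0+tf_1\sigma_3+t^2f_2J,
\]
where the scalars $f_0,f_1,f_2$ are analytic in $(k,t^2,p)$, $f_1$ is even in $k$, and $f_2$ is odd in $k$. Since $\det\mathcal S=1$ and $f_0$ is near $1$, it suffices to arrange
\begin{equation}\label{target}
f_1=t^{-1}\sinh t+O(k^{M+1}),\qquad f_2=O(k^{M+1}).
\end{equation}
At $t=0$ these finitely many equations say that, for $0\le j\le M$,
\begin{equation}\label{moments}
\int x^jp(x)\,dx=\delta_{j0}\quad(j\text{ even}),\qquad
\iint|x-y|^jp(x)p(y)\,dx\,dy=0\quad(j\text{ odd}).
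\end{equation}

We first solve \eqref{moments} in the Schwartz class. Let $\widehat p\in C_c^\infty$ be real, even, and equal to $1$ near $0$. The first group of equations holds. The second becomes $\int(\widehat p(\xi)^2-1)\xi^{-j-1}d\xi=0$ for odd $j\le M$. Take $\widehat p(\xi)=\chi(\xi/L)\sqrt{1+g(\xi)}$, where $\chi$ is an even cutoff equal to $1$ on $[-1,1]$, and $g$ is even and supported in $1<|\xi|<2$. The cutoff contributes $O(1/L)$ to each integral. For large $L$, this is cancelled by a small $g$ from a fixed finite-dimensional space.

The differential of \eqref{moments} at $p$ is integration against the even functions $x^j$ ($j$ even) and $2|x|^j*p$ ($j$ odd). On a punctured neighborhood of $0$, their Fourier transforms are zero and nonzero multiples of $\xi^{-j-1}$, respectively. So they are linearly independent, and the differential is bijective on some finite-dimensional space $X$ of real even functions in $C_c^\infty$.

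Approximate $p$ in the Schwartz topology by a real even function in $C_c^\infty$, and correct it within $X$ by the implicit function theorem. This gives a solution $p_0\in C_c^\infty$ of \eqref{moments} at which the differential is still bijective on $X$. The analytic implicit function theorem now solves \eqref{target} in $p_0+X$, analytically in $t^2$. Finally, replacing $q$ by $w^{-1}q(\cdot/w)$ replaces $\mathcal S(k)$ by $\mathcal S(wk)$, so the support can be placed in $(-1,1)$.
\end{proof}

For small $w>0$ and $t=O(w^6)$, we replace the jumps \eqref{jump} by
\begin{equation}\label{qdef}
q(x)=\sum_{n\in\Z}\frac{\omega_n}{w}\,q_t\Big(\frac{x-n}{w}\Big).
\end{equation}
Then $|q|+|q'|=O(w^4)$, and $q$ is odd if $\omega$ is odd.

\begin{prop}\label{p:smooth}
Fix $M$, $\Lambda$, $C_0$ and flat $V$, $\eps$. Let $w$ be small, let $|t|\le C_0w^6$, and define $q$ by \eqref{qdef}. Every $\lambda\le\Lambda$ in $\spec\cH[D_q]$ satisfies $|\lambda-E_j(\theta)|\le Cw^M$ for some $j\le C$ and some $\theta\in[0,\pi]^d$ with $|\Delta(\theta_i,t)|\le2$ for all $i$.

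The constant $C$ and the required smallness of $w$ do not depend on $\omega$ or $P$. They depend on $V,\eps$ only through $\delta_0$, $\inf\eps$, and finitely many $C^r$ norms.
\end{prop}

\begin{proof}
By Floquet theory, we may assume that $\cH[D_q]U=\lambda U$ for a smooth $U$ on a torus $(\R/L\Z)^d$, with $L\in P\N$ and $\|U\|=1$. No constant below depends on $L$. Let $D=D_q$, $\mathbf L=1+\sum_iD_i^2$, and $\|U\|_r=\|\mathbf L^{r/2}U\|$.

\emph{Step 1: regularity.} Call a smooth $\Z^d$-periodic matrix function $G$ admissible if, on the $i$th collar, it is independent of $x_i$ and commutes with $\sigma_3^{(i)}$, for every $i$. Both $V$ and $g_{ij}$ are admissible. Since $q(x_i)$ is supported in the $i$th collar,
\[
D_iG=(J_iGJ_i^{-1})D_i-J_i(\partial_iG).
\]
Both coefficients on the right are admissible and do not involve $q$. So $G$ is bounded for each norm $\|\cdot\|_r$, uniformly in $q$. Applying the identity twice shows that $[D_i^2,G]$ is of first order in $D_i$. Hence $\|[\mathbf L^m,\cH[D]]U\|\le C_m\|U\|_{2m+1}$. Applying \eqref{hodge} to $\mathbf L^mU$, we get $\|U\|_{2m+1}^2\le C_m\|U\|_{2m+1}\|U\|_{2m}$. By interpolation, $\|U\|_r\le C_r$ for every $r$.

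\emph{Step 2: an approximate intertwiner in one variable.} We work on the unit interval centered at an integer, say $0$. Let $\Phi(x,k)$ be the matrix solution of $D\Phi=k\Phi$ with $\Phi(0,k)=1$. Let $\Phi^\star$ be the solution of $D_\star\Phi^\star=k\Phi^\star$ that equals $\Phi$ for $x\le-w$. Their Taylor coefficients in $k$ satisfy $D\Phi_j=\Phi_{j-1}$ and $D_\star\Phi_j^\star=\Phi_{j-1}^\star$. Both solutions are bounded for $|x|\le w$, $|k|\le1/w$. So $\Phi_j$ and $\Phi^\star_j$ are $O(w^j)$ on $[-w,w]$. By Lemma~\ref{l:profile}, they agree outside $[-w,w]$ when $j\le M$.

For smooth $Y$, put $Y_j=(D^jY)(0)$ and
\[
\rho=Y-\sum_{j\le M}\Phi_jY_j,\qquad
\Theta Y=\rho+\sum_{j\le M}\Phi_j^\star Y_j=Y+\sum_{j\le M}(\Phi_j^\star-\Phi_j)Y_j .
\]
Define $\Theta Y$ in the same way near every integer. We have $D^j\rho(0)=0$ for $j\le M$, and $D^{M+1}\rho=D^{M+1}Y$. Therefore $\Theta Y$ satisfies \eqref{jump}, and $|\rho|\le Cw^{M+1}\sup_{[-w,w]}|D^{M+1}Y|$ on $[-w,w]$. Moreover,
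\[
D_\star\Theta Y-\Theta DY=q\sigma_1\rho-(\Phi_M^\star-\Phi_M)Y_{M+1}.
\]
As $|q|\le1$, we also have $\sum_n\sup_{|x-n|\le w}|Z|^2\le C(\|Z\|^2+\|DZ\|^2)$ for all smooth $Z$. It follows that
\begin{equation}\label{intertwine}
\|D_\star\Theta Y-\Theta DY\|\le Cw^M\|Y\|_{M+2},\qquad\|\Theta Y-Y\|\le Cw^{1/2}\|Y\|_{M+2}.
\end{equation}
Conjugation by $\sigma_3$ multiplies each of $\Phi_j$, $\Phi_j^\star$, $D^j$ by $(-1)^j$. So $\Theta$ commutes with $\sigma_3$.

\emph{Step 3: a quasimode.} The map $\boldsymbol\Theta=\Theta^{\otimes d}$ commutes with $V$ and $g_{ij}$, because $V$ and $\eps$ are flat. Put $F_j=\sum_ig_{ij}D_iU$, so that $\sum_jD_jF_j=(\lambda-V)U$. Let $\widetilde U=\boldsymbol\Theta U$. Step~1 and the tensor products of the bounds \eqref{intertwine} give $\|\widetilde U\|\ge\frac12$ and
\[
\sum_ig_{ij}(D_\star)_i\widetilde U=\boldsymbol\Theta F_j+O(w^M),\qquad
\sum_j(D_\star)_j\boldsymbol\Theta F_j=(\lambda-V)\widetilde U+O(w^M)
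\]
in $L^2$. Thus $(\cH[D_\star]-\lambda)\widetilde U=O(w^M)$ in the dual of the form domain. By the spectral theorem, $\lambda$ is within $Cw^M$ of an eigenvalue of $\cH[D_\star]$. Lemma~\ref{l:fold} completes the proof.
\end{proof}

\subsection{Realization by a Dielectric}
By \eqref{zeroforms}, the results so far suffice for Schr\"odinger operators. On $1$-forms in $\R^3$, which we identify with vector fields,
\begin{equation}\label{oneforms}
\sd^*\sd\,u=(\nabla+\mathbf q)\times\big((\nabla-\mathbf q)\times u\big),\qquad\mathbf q=(q(x_1),q(x_2),q(x_3)).
\end{equation}
This perturbation of $\curl\curl$ is not a change of permittivity. We imitate it, to any prescribed order, by a weak and rapidly oscillating anisotropic permittivity. The operator $\cM_\eps$ is defined in the same way when $\eps$ is a field of positive symmetric matrices.

Let $\G$ be the group of matrices $\operatorname{diag}(\pm1,\pm1,\pm1)$. For $p,\xi\in\R^3$ and $n\in\R^3\setminus\{0\}$, put
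\[
\Gamma(p,z)=\frac{z-pp^T}{|p|^2-z},\qquad
\Gamma_n(\xi)=\Gamma(n+\xi,|\xi|^2)=\frac{|\xi|^2-(n+\xi)(n+\xi)^T}{|n|^2+2n\cdot\xi}.
\]
Scalars stand for multiples of the identity. Note that $(|p|^2-pp^T-z)\Gamma(p,z)=z$. The next lemma selects the frequencies of the oscillation.

\begin{lemma}\label{l:jets}
Let $N\in\N$. There are a finite $\G$-invariant set $\cN\subset\Z^3\setminus\{0\}$ and real symmetric matrices $b_n$, $n\in\cN$, with $b_{On}=Ob_nO$ for $O\in\G$, such that the following hold modulo $O(|\xi|^N)$.
\begin{enumerate}
\item[(a)] Every complex $3\times3$ matrix polynomial in $\xi$ equals $\sum_nb_n\Gamma_n(\xi)v_n$ for some complex symmetric matrices $v_n$.
\item[(b)] $\sum_nb_n\Gamma_n(\xi)b_n=\kappa(|\xi|^2)+\kappa_1(|\xi|^2)\xi\xi^T$ for some real polynomials $\kappa,\kappa_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By a jet we mean a Taylor polynomial of degree less than $N$ at $\xi=0$. Let $\mathcal V$ be the complex span of the jets of $b\Gamma_nv$, over all $n\ne0$ and all real symmetric $b,v$. We claim that $\mathcal V$ contains all jets. Since $\Gamma_{cn}(\xi)=\Gamma_n(\xi/c)$, the space $\mathcal V$ is the sum of its homogeneous parts $\mathcal V_j$. Taking $b=aa^T$ and $v=a'a'^T$ shows that it contains $(a^T\Gamma_na')\,aa'^T$ for all $a,a'\in\R^3$.

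Let $j\ne2$, and let $a,a'$ be orthonormal. We check that the degree $j$ parts of $a^T\Gamma_na'$, as $n$ varies, span all scalar homogeneous polynomials of degree $j$. For $j\le1$, note that $a^T\Gamma_n(\xi)a'=-\psi(n+\xi)+O(|\xi|^2)$ with $\psi(p)=(a\cdot p)(a'\cdot p)/|p|^2$. Neither $\psi$ nor any of its directional derivatives vanishes identically, which suffices. For $j\ge3$, use
\[
a^T\Gamma_n(\xi)a'=-\tfrac14(a\cdot\nabla_n)(a'\cdot\nabla_n)(\zeta\log\zeta),\qquad\zeta=|n|^2+2n\cdot\xi .
\]
The degree $j$ part of $\zeta\log\zeta$ is a nonzero multiple of $(n\cdot\xi)^j|n|^{2-2j}$. A nonzero linear functional on the homogeneous polynomials of degree $j$ maps it to a nonzero function of $n$, homogeneous of degree $2-j<0$. Such a function is not annihilated by $(a\cdot\nabla_n)(a'\cdot\nabla_n)$, as one sees by integrating along lines from infinity.

The matrices $aa'^T$ with $a\perp a'$ span the traceless matrices, so $\mathcal V_j$ contains all traceless elements. Every trace also occurs, since $\tr\big(\Gamma_n(aa'^T+a'a^T)\big)=2a^T\Gamma_na'$. This proves the claim for $j\ne2$.

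For a unit vector $a$, the quadratic part of $a^T\Gamma_na$ is $|n|^{-2}(|\xi|^2-(\tilde a\cdot\xi)^2)$, where $\tilde a$ is the reflection of $a$ in $n^\perp$. As $\tilde a$ runs over the sphere, these span all quadratic forms. Spanning is an open condition, so it persists for $a^T\Gamma_na'$ on an open set of pairs $(a,a')$. The corresponding $aa'^T$ span all matrices. This proves the claim for $j=2$.

Choose a countable dense set $\mathcal D$ of pairs $(n,b)$, with $n\in(\Q\setminus\{0\})^3$, such that distinct pairs have disjoint orbits $\G n$. By the claim, (a) holds for a finite subset $\mathcal D_0$.

Call a real symmetric matrix jet $f$ covariant if $f(O\xi)=Of(\xi)O^T$ for all $O\in\mathrm O(3)$. These are exactly the jets on the right side of (b). Let $\Psi(n,b)$ be the class of $b\Gamma_nb$ modulo covariant jets. The mean of $\Psi(On,ObO^T)$ over $\mathrm O(3)$ is zero. By continuity, a linear functional that is nonnegative on $\Psi(\mathcal D)$ must therefore vanish on it. So the convex cone generated by $\Psi(\mathcal D)$ is a linear subspace, and it contains $-\sum_{\mathcal D_0}\Psi$. We obtain a finite set containing $\mathcal D_0$ and positive weights $\tau$ on it with $\sum\tau\Psi=0$. Replace each $b$ by $\sqrt\tau\,b$, add the images of the pairs under $\G$, and multiply all $n$ by a common denominator.
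\end{proof}

\begin{prop}\label{p:dielectric}
Fix a flat $\eps>0$, a compact interval $I\subset(0,\infty)$, and $M\in\N$. Let $\kappa$ be given by Lemma~\ref{l:jets} with $N=M+5$. Let $w\to0$ through values with $(2\pi w^2)^{-1}\in\N$, and for each $w$ let $\omega$ be an odd sequence of some period $P$. For $\lambda\in I$, let $\cH_\lambda$ be the operator $\cH[D_q]$ with $V=0$, with $t=w^6\lambda$ in \eqref{qdef}, and with $\eps$ replaced by the flat function
\[
\eps_\lambda=\eps\big(1+w^2\kappa(w^4\lambda\eps)\big).
\]
For small $w$ there is a smooth $P\Z^3$-periodic field $\widehat\eps$ of real symmetric matrices, independent of $\lambda$, such that $\|\widehat\eps-\eps\|_\infty=O(w)$, $\widehat\eps(Ox)=O\widehat\eps(x)O$ for $O\in\G$, and
\[
\lambda\in I\cap\spec\cM_{\widehat\eps}\quad\Longrightarrow\quad\dist(\lambda,\spec\cH_\lambda)<w^M .
\]
\end{prop}

\begin{proof}
We use a two-scale expansion, as in \cite{BLP}. Put $y=x/w$, $\mu=w^2\lambda$, and $\mathsf e(y)=\eps(wy)$. In this proof all derivatives are taken in $y$, and $\sd$ and $\mathbf q$ are rescaled accordingly.

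\emph{Step 1: formal series.} Let $\sR$ be the algebra of families, indexed by $w$, of smooth complex $(P/w)\Z^3$-periodic functions of $y$ whose $C^r$ norms are bounded uniformly in $w$ for each $r$. Consider $3\times3$ matrix differential operators with coefficients in $\sR[\mu]$. Give each derivative weight $1$, and give $\mu$ weight $2$. Let $h$ be a formal variable, which will be set equal to $w$ in Step~4. Let $\sA$ be the algebra of series $\sum_{j\ge0}h^jQ_j$ in which $Q_j$ has weight at most $j$. A series is invertible if $Q_0$ is. We write $O(h^N)$ for a series with $Q_j=0$ for $j<N$.

Replacing $-ih\nabla$ by $\xi$ and $h^2\mu\mathsf e$ by $z$ identifies $\sA/h\sA$ with the matrix power series in $(\xi,z)$ over $\sR$. We call the image of a series its \emph{symbol}, and we give $z$ degree $2$. The symbol map respects products and adjoints. An operator, or its symbol, is \emph{invariant} if it commutes with complex conjugation and with the maps $u\mapsto Ou(O\,\cdot)$, $O\in\G$.

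We have $t=w^4\mu$. By Lemma~\ref{l:profile}, the rescaled $\mathbf q$ is the value at $h=w$ of a series $\sum_{j\ge1}(h^4\mu)^j\mathbf a_j$ with $\mathbf a_j\in\sR^3$. This series converges in each $C^r$ norm, uniformly in $w$. So \eqref{oneforms} gives
\[
T:=\sd^*\sd-\mu\eps_\lambda=\curl\curl-\mu(\mathsf e+S_*),\qquad S_*\in h^2\mathsf e\,\kappa(h^2\mu\mathsf e)+h^3\sA .
\]
The series $S_*$ is formally self-adjoint. It is invariant because $q$ is odd.

\emph{Step 2: the effective operator.} We look for $\widehat\eps=\mathsf e+W$, where
\[
W=\sum_{n\in\cN}e^{in\cdot y/h}W_n
\]
is invariant, and each $W_n$ is a symmetric matrix over $\sR[h]$ with $W_n=h\mathsf eb_n+O(h^2)$. In particular $W_{-n}=W_n^*$. Put $W_n=0$ for $n\notin\cN$, and let $\widehat T=\curl\curl-\mu\widehat\eps$.

For $n\ne0$, write $p=n-ih\nabla$ and $s=h^2\mu$. Conjugation by $e^{in\cdot y/h}$ turns $h^2(\curl\curl-\mu\mathsf e)$ into $m_n=|p|^2-pp^T-s\mathsf e$. There is $G_n\in\sA$ with $m_nG_n=s$. To see this, put
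\[
Q=-p(p^T\mathsf ep)^{-1}p^T,\qquad Q'=|p|^{-2}(1+\mathsf eQ).
\]
Then $p^TQ'=0$, and hence $m_n(Q+sQ')=s(1-s\mathsf eQ')$. So we may take $G_n=(Q+sQ')(1-s\mathsf eQ')^{-1}$. Any two solutions $G,G'$ satisfy $sG'=G^*m_nG'=sG^*$. Thus $G_n$ is unique and self-adjoint. Its symbol is $\mathsf e^{-1}\Gamma(n+\xi,z)$.

Let $K_0=1$, and solve $K_n=G_n\sum_{n'}W_{n-n'}K_{n'}$ for $n\ne0$ by iteration. Only finitely many $n$ occur at each order in $h$. The operator $K=\sum_ne^{in\cdot y/h}K_n$ satisfies
\begin{equation}\label{effective}
\widehat TK=\curl\curl-\mu(\mathsf e+S),\qquad
S=\sum_{r\ge1}\ \sum_{n_1,\dots,n_r\ne0}W_{-n_1}G_{n_1}W_{n_1-n_2}\cdots G_{n_r}W_{n_r}.
\end{equation}
The series $S$ lies in $h^2\sA$, and it is self-adjoint and invariant.

\emph{Step 3: matching.} Let $\Pi=-h^2\nabla\dv$, whose symbol is $\xi\xi^T$. For invariant $Y,Z\in h^2\sA$, put $X=sY+\Pi Z$. Since $\curl\Pi=0$,
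\[
TX=\mu\widetilde X,\qquad\text{where }\widetilde X=h^2TY-(\mathsf e+S_*)\Pi Z\in h^2\sA .
\]
Together with \eqref{effective}, this gives
\begin{equation}\label{match}
\widehat TK=(1+X)^*T(1+X)-\mu F,\qquad F=S-S_*+\widetilde X+\widetilde X^*+X^*\widetilde X .
\end{equation}
Here $F$ is self-adjoint and invariant. We choose $W,Y,Z$ so that $F=O(h^N)$.

Suppose $Y$ and $Z$ are changed by $h^r$ times invariant operators with symbols $\phi$ and $-\mathsf e^{-1}(\phi+\phi')$. Then $\widetilde X$ changes by $h^r$ times an operator with symbol
\begin{equation}\label{gauge}
(|\xi|^2-z)\phi+\xi\xi^T\phi' .
\end{equation}

Start with $W_n=h\mathsf eb_n$. The symbol of $h^{-2}(S-S_*)$ is $\mathsf e\sum_nb_n\Gamma(n+\xi,z)b_n-\mathsf e\kappa(z)$. By Lemma~\ref{l:jets}(b) and division by $|\xi|^2-z$, it has the form \eqref{gauge} up to terms of degree at least $N$. Choose $Y,Z$ so that the symbol of $h^{-2}\widetilde X$ is $-\frac12$ times this expression. Then $F\in h^3\sA+O(h^N)$.

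Suppose now that $F\in h^r\sA+O(h^N)$ with $3\le r<N$. Drop the terms of order $h^N$ and higher, divide by $h^r$, and call the resulting symbol $\varsigma$. It is Hermitian and invariant. By Lemma~\ref{l:jets}(a) and division by $|\xi|^2-z$, there are symmetric matrices $v_n$ over $\sR$ and a symbol $\phi$ such that
\[
\sum_nb_n\Gamma(n+\xi,z)v_n+(|\xi|^2-z)\phi=-\tfrac12\varsigma
\]
up to terms of degree at least $N$. Averaging over complex conjugation and $\G$, we may assume that $\phi$ and $\sum_ne^{in\cdot y/h}v_n$ are invariant. Add $h^{r-1}v_n$ to $W_n$, and change $Y,Z$ as above with $\phi'=0$.

Modulo $h^{r+1}\sA$, the only new terms in $S$ contain one factor $h^{r-1}v_{\pm n}$ and one factor $h\mathsf eb_n$; this uses $2r-2\ge r+1$. The term $X^*\widetilde X$ changes only within $h^{r+2}\sA$. So $\varsigma$ changes by $-\frac12\varsigma-\frac12\varsigma^*=-\varsigma$, and now $F\in h^{r+1}\sA+O(h^N)$. After finitely many steps, $F=O(h^N)$.

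\emph{Step 4: invertibility.} Set $h=w$. The field $\widehat\eps$ has the stated size and symmetry. It is $P\Z^3$-periodic in $x$ by the condition on $w$. Truncate $K(1+X)^{-1}$ and $(1+X)^*$ after order $h^{N+1}$, and call the results $K'$ and $U'$. By \eqref{match}, there is an $r$ independent of $w$ such that, uniformly for $\lambda\in I$,
\begin{equation}\label{errors}
\|\widehat TK'-U'T\|_{H^r\to L^2}\le Cw^N,\qquad\|U'-1\|_{H^r\to L^2}\le Cw^2 .
\end{equation}

Suppose that $\dist(\lambda,\spec\cH_\lambda)\ge w^M$. In the variable $y$, the operator $w^2\cH_\lambda=\sd^*\sd+\sd\eps_\lambda^{-1}\sd^*$ is uniformly strongly elliptic, and its coefficients are bounded in every $C^r$ norm. So its resolvent at $\mu$ maps $H^{r-1}$ to $H^{r+1}$ with norm $O(w^{-M-2})$. We may assume $r\ge3$. For a $1$-form $f\in H^r$, put
\[
\Omega=(w^2\cH_\lambda-\mu)^{-1}\sd(\eps_\lambda^{-1}f),\qquad u=(\mu\eps_\lambda)^{-1}(\sd^*\Omega-f).
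\]
Applying $\sd^*\sd$ to the equation for $\Omega$ gives $(w^2\cH_\lambda-\mu)\sd^*\sd\Omega=0$, and so $\sd^*\sd\Omega=0$. It follows that $\sd u=\Omega$ and $Tu=f$. Also $\|u\|_{H^r}\le Cw^{-M-4}\|f\|_{H^r}$. Since $N=M+5$, \eqref{errors} yields
\begin{equation}\label{low}
\|\widehat TK'u-f\|\le Cw\|f\|_{H^r}.
\end{equation}

By the Lax--Milgram lemma, any $f\in L^2$ can be written as $\widehat\eps u_0+f'$, with $\curl u_0=0$, $\dv f'=0$, and $\|u_0\|+\|f'\|\le C\|f\|$. Split $f'=f_1+f_2$, where $f_1$ has Fourier support inside the unit ball and $f_2$ outside it. Then
\[
\widehat T(-\mu^{-1}u_0)=\widehat\eps u_0,\qquad\widehat T(-\Delta)^{-1}f_2=f_2+O(w^2\|f\|),
\]
and \eqref{low} applies to $f_1$. For small $w$, we obtain a bounded right inverse of $\widehat T$ up to an error of norm at most $\frac12$. So the self-adjoint operator $\widehat T$ is surjective, hence invertible. The operators $\widehat\eps^{-1/2}\curl\curl\widehat\eps^{-1/2}$ and $\curl\widehat\eps^{-1}\curl$ have the same nonzero spectrum. Undoing the dilation, we get $\lambda\notin\spec\cM_{\widehat\eps}$.
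\end{proof}

\subsection{Proof of Theorem}
Two known results will exclude eigenvalues.

\begin{theorem}[{\cite[Theorem 1.1]{Simon}}]\label{t:wonder}
In a complete metric space of self-adjoint operators on a separable Hilbert space, in which convergence implies strong resolvent convergence, the operators without eigenvalues form a $G_\delta$ set.
\end{theorem}

\begin{theorem}[\cite{Thomas}, {\cite[Theorem XIII.100]{RS}}, \cite{Morame}]\label{t:ac}
If $V$ and $\eps>0$ are smooth, scalar, and periodic, then $H_V$ and $\cM_\eps$ have purely absolutely continuous spectrum.
\end{theorem}

The remaining ingredient is a statement about periodic coefficients. Call a set \emph{$(\alpha,\delta)$-thin} if it is covered by finitely many open intervals $I_j$ with $\sum_j|I_j|^\alpha<\delta$.

\begin{theorem}\label{t:periodic}
Let $I$ be a compact interval and $\alpha,\delta>0$.
\begin{enumerate}
\item[(a)] The $V\in\sP$ for which $I\cap\spec H_V$ is $(\alpha,\delta)$-thin are dense in $\sL$.
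\item[(b)] If $I\subset(0,\infty)$, the positive $\eps\in\sP$ for which $I\cap\spec\cM_\eps$ is $(\alpha,\delta)$-thin are dense in $\sL_+$.
\end{enumerate}
\end{theorem}

Theorem~\ref{t:main} follows from these three theorems. Indeed, $\sL$ is complete, and $\sL_+$ is complete in the metric $\|\log\eps-\log\eps'\|_\infty$. Both families of operators are continuous in the norm resolvent sense, so thinness of the spectrum in $I$ is an open condition. Intersect the resulting dense open sets over $\alpha=\delta=1/n$, with $I=[-n,n]$ or $I=[1/n,n]$. On the intersection the spectrum has Hausdorff dimension zero, and so there is no absolutely continuous part. By Theorems~\ref{t:wonder} and \ref{t:ac}, there are no eigenvalues on another dense $G_\delta$ set, and in particular no isolated points of the spectrum.

To return from matrix to scalar permittivities we use $H$-convergence; see \cite[Chapter~1]{Allaire}. This convergence is local, commutes with reflections, and follows from almost everywhere convergence. We need the case of equal volume fractions in the theorem of Murat--Tartar and Lurie--Cherkaev.

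\begin{theorem}[{\cite[Theorems 2.1.2 and 2.2.13]{Allaire}}]\label{t:closure}
Let $0<\beta<1$. Consider a measurable field of real symmetric matrices on a cube in $\R^3$. Suppose that, almost everywhere, its eigenvalues $\nu_1,\nu_2,\nu_3$ lie in $[1-\beta^2,1]$ and satisfy
\[
\sum_i\frac1{\nu_i-1+\beta}\le\frac1{\beta-\beta^2}+\frac2\beta,\qquad
\sum_i\frac1{1+\beta-\nu_i}\le\frac1{\beta+\beta^2}+\frac2\beta .
\]
Then it is an $H$-limit of scalar functions with values in $\{1-\beta,1+\beta\}$.
\end{theorem}

All these inequalities are strict at $\nu_i=1-\beta^2/3$. The two displayed ones reduce there to $2\beta^2>0$.

\begin{lemma}\label{l:usc}
Let $\eps_m$ be uniformly bounded, uniformly positive, symmetric matrix fields with a common period lattice, and suppose they $H$-converge to $\eps$. If $\lambda_m\in\spec\cM_{\eps_m}$ and $\lambda_m\to\lambda>0$, then $\lambda\in\spec\cM_\eps$.
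\end{lemma}

\begin{proof}
Take divergence-free Bloch waves $\mathbf H_m$ at $\lambda_m$, normalized on a period cell. They are bounded in $H^1_{\rm loc}$. Along a subsequence they converge in $L^2_{\rm loc}$ to a nonzero Bloch field $\mathbf H$, and $\mathbf E_m=\eps_m^{-1}\curl\mathbf H_m$ converges weakly to some $\mathbf E$. From $\curl\mathbf E_m=\lambda_m\mathbf H_m$ we get $\curl\mathbf E=\lambda\mathbf H$.

Let $a\in\R^3$. On any ball, $H$-convergence provides gradients $\nabla v_m\rightharpoonup a$ such that $\eps_m\nabla v_m\rightharpoonup\eps a$ and $\dv(\eps_m\nabla v_m)$ is independent of $m$. Apply the div-curl lemma to both sides of $\mathbf E_m\cdot\eps_m\nabla v_m=\curl\mathbf H_m\cdot\nabla v_m$. This gives $\eps\mathbf E=\curl\mathbf H$, so $\mathbf H$ is a Bloch wave for $\cM_\eps$ at $\lambda$.
\end{proof}

It remains to prove Theorem~\ref{t:periodic}.

\begin{proof}[Proof of Theorem~\ref{t:periodic}]
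It suffices to approximate a smooth $f\in\sP$. After a dilation, we may assume that $f$ has period $1$. Let $\tau$ be smooth, odd, zero near $0$, and uniformly close to the identity, with $\tau(x+1)=\tau(x)+1$. Then $f(\tau(x_1),\dots,\tau(x_d))$ is flat and close to $f$. So we may assume that the given $V$ or $\eps$ is flat.

Fix $M$ with $M\alpha>174d$. For small $w$, put $\eta=w^6$ and take $\omega$, $P$, $k_l$ from Proposition~\ref{p:thin}. We apply that proposition with the interval $[1,2]$ in case (a), and with $I$ in case (b). Then $P\le w^{-174}$ and $e^{-1/\eta}\le w^M$. A set covered by $O(P^d)$ intervals of length $O(w^M)$ is therefore $(\alpha,\delta)$-thin for small $w$.

(a) Take $\eps=1$ and $t=w^6$. The potential $\widetilde V=V+\sum_i(q'+q^2)(x_i)$ lies in $\sP$, and $\|\widetilde V-V\|_\infty=O(w^4)$. By \eqref{zeroforms} and Propositions~\ref{p:smooth} and \ref{p:thin}, every point of $I\cap\spec H_{\widetilde V}$ is within $Cw^M$ of one of the $O(P^d)$ numbers
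\[
E_j\big(k_{l_1}(t),\dots,k_{l_d}(t)\big),\qquad j\le C .
\]

(b) Take $\widehat\eps$ from Proposition~\ref{p:dielectric}, and write $E_j(\theta;\eps_\lambda)$ for the Bloch eigenvalues with $V=0$ and coefficient $\eps_\lambda$. By Propositions~\ref{p:dielectric}, \ref{p:smooth}, and \ref{p:thin}, every $\lambda\in I\cap\spec\cM_{\widehat\eps}$ satisfies
\[
\big|\lambda-E_j\big(k_{l_1}(w^6\lambda),k_{l_2}(w^6\lambda),k_{l_3}(w^6\lambda);\eps_\lambda\big)\big|\le Cw^M
\]
for one of $O(P^3)$ choices of $(j,l_1,l_2,l_3)$. The subtracted term has Lipschitz constant $O(w^6)$ in $\lambda$. So each choice confines $\lambda$ to an interval of length $O(w^M)$. Hence $I\cap\spec\cM_{\widehat\eps}$ is $(\alpha,\delta)$-thin for small $w$.

Finally we remove the anisotropy. Fix a small $\beta>0$. Choose a function $\eps^\sharp$ that is uniformly close to $\eps/(1-\beta^2/3)$ and constant on the cubes of a fine subdivision of the grid $\frac12\Z^3$. For small $w$, Theorem~\ref{t:closure} applies to $\widehat\eps/\eps^\sharp$ on each cube. So on $(0,P/2)^3$, the field $\widehat\eps$ is an $H$-limit of scalar functions $\eps_m$ with $|\eps_m-\eps|\le2\beta\eps$.

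Extend each $\eps_m$ evenly in each coordinate and $P\Z^3$-periodically. By the symmetry of $\widehat\eps$, the $H$-convergence holds on $\R^3$. By Lemma~\ref{l:usc}, the open intervals covering $I\cap\spec\cM_{\widehat\eps}$ also cover $I\cap\spec\cM_{\eps_m}$ for some $m$. By the same lemma, this persists when $\eps_m$ is mollified with a sufficiently narrow radial kernel. The result is a positive element of $\sP$ within $3\beta\|\eps\|_\infty$ of $\eps$. Since $\beta$ was arbitrary, the proof is complete.
\end{proof}

\end{document}
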